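\documentclass[reqno,10pt]{amsart}
\usepackage{amsfonts,amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\rr}{\mathbb{R}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\la}{\lambda}
\newcommand{\ga}{\gamma}
\newcommand{\eps}{\epsilon}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\pa}{\partial}
\newcommand{\Om}{\Omega}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cU}{\mathcal{U}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title[Mass quantization without energy bounds]{Mass quantization without energy bounds and infinitely many solutions for the sinh-Poisson equation}
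\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the problem
$$-\Delta u=\la(e^u-e^{-u})\ \hbox{in}\ \Om,\qquad u=g\ \hbox{on}\ \pa\Om,$$
in a smooth bounded simply connected planar domain. We prove that the masses $\la\int_\Om e^{\pm u}$ of every solution satisfy a sharp $8\pi$-periodic version of Bol's isoperimetric inequality. For $g=0$ they lie within $\la|\pa\Om|^2/2\pi$ of a multiple of $8\pi$, however large they are.

We deduce that, for $\la$ below an explicit threshold independent of $k$, all the pairs of masses $4\pi k(k\pm1)$ of Jost-Wang-Ye-Zhou and Grossi-Pistoia are attained up to an error $O(\la)$, uniformly in $k$. In particular there are infinitely many solutions, with no symmetry of $\Om$ or $g$. In a disc there are infinitely many solutions for every $\la>0$ and every $g$. The same results hold for the Tzitz\'eica equation. The inequality extends to all Toda systems with a symmetrizable generalized Cartan matrix and to constant mean curvature discs.
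\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with the Dirichlet problem
\begin{equation}\label{p}
-\Delta u=\la\left(e^u-e^{-\ga u}\right)\quad\hbox{in}\ \Om,\qquad u=g\quad\hbox{on}\ \pa\Om .
\end{equation}
Throughout, $\Om\subset\rr^2$ is a smooth bounded simply connected domain, $\la>0$, $g\in C^\infty(\pa\Om)$ and $\ga\in\{1,2\}$. Solutions are classical, hence smooth in $\overline\Om$. The masses of a solution are
$$m_+:=\la\int_\Om e^u\,dx,\qquad m_-:=\ga\la\int_\Om e^{-\ga u}\,dx .$$

Our main interest is the sinh-Poisson equation, $\ga=1$. It is the mean field equation of point vortices of two signs \cite{mapu}, and it is the Gauss equation behind Wente's constant mean curvature tori \cite{w,s}. The case $\ga=2$ is the Tzitz\'eica equation.

Let us recall what is known for $\ga=1$ and $g=0$. Consider a sequence of solutions with $\la\to0$ and \emph{bounded masses}. Jost-Wang-Ye-Zhou \cite{jwyz} proved that the masses concentrating at a blow-up point are multiples of $8\pi$, as in the theory of Brezis-Merle \cite{bm} and Li-Shafrir \cite{ls} for the Liouville equation. By an identity of Ohtsuka-Suzuki \cite{os}, they are then of the form
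\begin{equation}\label{pairs}
\big(4\pi k(k+1),\ 4\pi k(k-1)\big),\qquad k\in\zz .
\end{equation}
Related results for variable coefficients, for the Tzitz\'eica equation and for Toda systems are in \cite{jwy,jy,lwyz}, again under a bound on the masses. Solutions with several blow-up points having $|k|=1$ were built in \cite{bp,bpw}. Grossi-Pistoia \cite{gp} realized every pair \eqref{pairs} by a tower of bubbles, when the domain is symmetric about the origin and $\la$ is less than some $\la_k$.

In all these results the mass is fixed first and $\la$ is then taken small. They say nothing about the solutions of large mass of a given equation. This leads to the following question.

\smallskip
{\em (Q)\quad For a fixed $\la$, are the masses of all solutions quantized? Do all the pairs \eqref{pairs} occur simultaneously, and without symmetry?}
\smallskip

We answer both parts. Set
$$\ell_+:=\int_{\pa\Om}\left(\la e^{g}\right)^{1/2}ds,\qquad \ell_-:=\int_{\pa\Om}\left(\ga\la e^{-\ga g}\right)^{1/2}ds .$$
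These numbers depend only on the data of \eqref{p}. Let $\cI$ be the $8\pi$-periodic function given by
$$\cI(m):=m(8\pi-m)\quad\hbox{for}\ 0\le m\le 8\pi .$$
It is Lipschitz continuous, its maximum is $\cI(4\pi)=16\pi^2$, and $\cI(m)\ge4\pi\dist(m,8\pi\zz)$.

\begin{thm}\label{main1}
Every solution of \eqref{p} satisfies
\begin{equation}\label{bol}
\cI(m_+)\le2\ell_+^2\qquad\hbox{and}\qquad\cI(m_-)\le2\ell_-^2 .
\end{equation}
In particular $\dist(m_\pm,8\pi\zz)\le\ell_\pm^2/2\pi$.
\end{thm}

For masses below $8\pi$, \eqref{bol} is the classical inequality of Bol (see \cite{ba,su}), which carries no information beyond $8\pi$. Theorem \ref{main1} says that the inequality repeats itself periodically. The function $\cI$ is optimal at every value of the mass, and the theorem is false in annuli (Proposition \ref{sharp}).

If $\ell_\pm^2<8\pi^2$, no mass can be an odd multiple of $4\pi$. The set of all solutions then splits into infinitely many isolated classes, and we can compute the degree of each one. Let
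$$\mathcal K_1:=\zz,\qquad\mathcal K_2:=\{k\in\zz:\ k\not\equiv1\ \mathrm{mod}\ 3\},$$
and for $k\in\mathcal K_\ga$ define the nonnegative integers
\begin{equation}\label{pq}
p_k:={k(k+1)\over\ga(\ga+1)},\qquad q_k:={k(k-\ga)\over\ga+1}.
\end{equation}
When $\ga=1$, $(8\pi p_k,8\pi q_k)$ is the pair \eqref{pairs}.

\begin{thm}\label{main2}
Assume $\ell_+^2<8\pi^2$ and $\ell_-^2<8\pi^2$. Then for every $k\in\mathcal K_\ga$ problem \eqref{p} has a solution with
$$|m_+-8\pi p_k|\le{\ell_+^2\over2\pi}<4\pi,\qquad|m_--8\pi q_k|\le{\ell_-^2\over2\pi}<4\pi .$$
In particular, \eqref{p} has infinitely many solutions.
\end{thm}

For $\ga=1$ and $g=0$ the hypothesis is $\la<8\pi^2/|\pa\Om|^2$. For general $g$ the constant $8\pi^2$ cannot be increased without losing some values of $k$ (Proposition \ref{soglia}). However, the solutions with $|k|$ large can survive far beyond this threshold. Let $\nu$ be the outer normal. If $x\cdot\nu>0$ on $\pa\Om$, write $\pa\Om$ as $r=r(\theta)$ in polar coordinates and set
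$$\mathcal E(\Om):=\int_{\pa\Om}{ds\over x\cdot\nu}-2\pi=\int_0^{2\pi}\Big({r'(\theta)\over r(\theta)}\Big)^2d\theta .$$

\begin{thm}\label{main3}
Assume that $x\cdot\nu>0$ on $\pa\Om$ and that
\begin{equation}\label{star}
\la\,\mathcal E(\Om)\max\Big\{\int_{\pa\Om}e^g\,x\cdot\nu\,ds,\ \ga\int_{\pa\Om}e^{-\ga g}\,x\cdot\nu\,ds\Big\}<8\pi^2 .
\end{equation}
Then for every $k\in\mathcal K_\ga$ with $|k|$ large, \eqref{p} has a solution with $|m_+-8\pi p_k|<4\pi$ and $|m_--8\pi q_k|<4\pi$.

In particular, if $\Om$ is a disc, \eqref{p} has infinitely many solutions for every $\la>0$ and every $g$. In this case they satisfy $m_+=8\pi p_k+O(1/|k|)$ and $m_-=8\pi q_k+O(1/|k|)$.
\end{thm}

If $\ga=1$ and $g=0$ the energy functional is even, so the mere existence of infinitely many solutions is classical, and what is new is the control of their masses. In all other cases there is no such symmetry. Infinite multiplicity is then usually sought by perturbation from symmetry \cite{bb,st,bl}; see \cite{bgt} for nonzero boundary data and \cite{sug,ste} for exponential growth. As far as we know, that method has not reached $\sinh u$ with $g\ne0$. It does not apply to $e^u-e^{-2u}$, which is not odd even to leading order. Superlinear problems without oddness are also the subject of the recent preprint \cite{ll}, which we do not use.

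Theorem \ref{main1} is a special case of a result on Toda systems. An integer matrix $A=(a_{lj})_{l,j=1}^M$ is a \emph{symmetrizable generalized Cartan matrix} if $a_{jj}=2$, $a_{lj}\le0$ for $l\neq j$, and $DA$ is symmetric for some positive diagonal matrix $D$.

\begin{thm}\label{toda}
Let $A$ be a symmetrizable generalized Cartan matrix. Let $\Phi_j\in C^\infty(\overline\Om)$ be holomorphic in $\Om$, and let the real functions $w_j\in C^\infty(\overline\Om)$ solve
\begin{equation}\label{sys}
-\Delta w_j={1\over2}\sum_{l=1}^Ma_{lj}|\Phi_l|^2e^{w_l}\quad\hbox{in}\ \Om,\qquad j=1,\dots,M .
\end{equation}
Then for every $j$
$$\cI(m_j)\le2\ell_j^2,\qquad\hbox{where}\quad m_j:=\int_\Om|\Phi_j|^2e^{w_j}dx,\quad\ell_j:=\int_{\pa\Om}|\Phi_j|e^{w_j/2}ds .$$
\end{thm}

Theorem \ref{main1} corresponds to the choice
\begin{equation}\label{diz}
w_1=u+\ln\la,\quad w_2=-\ga u+\ln(\ga\la),\quad\Phi_1=\Phi_2=1,\quad a_{12}=-2\ga,\quad a_{21}=-2/\ga .
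\end{equation}
The inequality for one component does not involve the others. Hence local quantization holds as soon as \emph{one} mass is bounded, and no assumption on the oscillation is needed.

\begin{cor}\label{loc}
Let $(w^n,\Phi^n)$ be a sequence of solutions of \eqref{sys} in a fixed open set. Assume that for one index $j$ the measures $|\Phi_j^n|^2e^{w_j^n}dx$ converge vaguely to a Radon measure $\mu$. Then every atom of $\mu$ has mass in $8\pi\zz$.
\end{cor}

\begin{cor}\label{cmc}
Let a closed disc be smoothly immersed in $\rr^3$ with constant mean curvature $1$, area $\mathsf A$ and boundary length $\mathsf L$. Then
$$\mathsf L^2\ge\delta(4\pi-\delta),\qquad\hbox{where}\ \delta:=\dist(\mathsf A,4\pi\zz).$$
\end{cor}

For $\mathsf A\le4\pi$ the last inequality is again Bol's; see \cite{bdc}.

Let us describe the proofs and the origin of their ingredients. System \eqref{sys} is the flatness condition of a connection with values in a Kac-Moody algebra. We let it act on a fundamental highest weight module, as in Leznov-Saveliev \cite{lesa}. Formally this gives a holomorphic disc in an infinite dimensional projective space, whose area and boundary length are $m_j$ and $\ell_j$ up to constants. This picture is familiar for $SU(n)$ Toda systems \cite{d}, and for harmonic maps through loop groups \cite{u,se}. The area is determined modulo a period by the holonomy of the boundary curve. The holonomy is bounded by the length through the isoholonomic inequality of quantum mechanics, see Montgomery \cite{m} and H\"ornedal-S\"onnerborn \cite{hs}. The point of this paper is that these facts combine into an estimate which does not see the interior of $\Om$. No blow-up analysis enters the proof of Theorem \ref{toda}.

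The degree is computed on the pattern of the proof of the Weyl-Kac denominator formula \cite{k}. It is supported on a parabola, because the degree of a rotation equivariant map is carried by the radial solutions (a classical principle, see \cite{iv}), and it changes sign under two reflections. For degree counting in mean field problems, where the masses are prescribed parameters, see \cite{cl,llwyz}. Theorem \ref{main3} uses one more observation: a large flux through $\pa\Om$ makes the boundary curve spiral, so that it is close to a much shorter curve.

Our theorems concern total masses. They do not locate the concentration points as $\la\to0$, so they do not decide the conjecture of \cite{gp} on towers at a single point of a non-symmetric domain. We also leave open whether \eqref{p} has infinitely many solutions for all $\la$ and $g$ in every domain.

The connection is introduced in Section \ref{uno} and truncated to finite dimensions in Section \ref{due}. Section \ref{tre} contains the proofs of Theorem \ref{toda} and its corollaries. Section \ref{quattro} is devoted to compactness and Section \ref{cinque} to Theorems \ref{main2} and \ref{main3}. The optimality statements are proved in the Appendix.

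\section{The connection and the choice of the module}\label{uno}

In Sections \ref{uno}--\ref{tre} we fix a solution of \eqref{sys}. After relabelling, it is enough to treat $j=1$. Hermitian products are linear in the first variable, and $z=x_1+\ii x_2$.

We need one fact from representation theory. The irreducible highest weight module of the Kac-Moody algebra of $A$, with highest weight the first fundamental weight, is unitarizable \cite[Theorem 11.7]{k}. Explicitly, there are a complex vector space $V$ with a positive definite Hermitian product, a unit vector $\xi_0\in V$, and linear operators $E_j,F_j,H_j$ on $V$ such that
\begin{equation}\label{km}
\begin{gathered}
{[H_l,H_j]}=0,\quad[E_l,F_j]=\delta_{lj}H_j,\quad[H_l,E_j]=a_{lj}E_j,\quad[H_l,F_j]=-a_{lj}F_j,\\
E_j^*=F_j,\qquad H_j^*=H_j,\qquad E_j\xi_0=0,\qquad H_j\xi_0=\delta_{j1}\xi_0 .
\end{gathered}
\end{equation}
Here $*$ is the formal adjoint. Moreover $V$ is the algebraic orthogonal sum of the finite dimensional spaces
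$$V_n:=\mathrm{span}\{F_{j_1}\cdots F_{j_n}\xi_0\},\qquad n\ge0,$$
and $F_j$, $H_j$, $E_j$ map $V_n$ into $V_{n+1}$, $V_n$, $V_{n-1}$ respectively.

By \eqref{km}, $\|F_j\xi_0\|^2=\delta_{j1}$. So $V_1$ is spanned by the unit vector $\xi_1:=F_1\xi_0$, and
\begin{equation}\label{xi1}
F_j\xi_0=\delta_{j1}\xi_1,\qquad H_j\xi_1=(\delta_{j1}-a_{j1})\xi_1 .
\end{equation}

\begin{lemma}\label{growth}
There is $C=C(A)$ such that for all $n$, $j$ and $\xi\in V_n$
$$\|H_j\xi\|+\|E_j\xi\|+\|F_j\xi\|\le C(n+1)\|\xi\| .$$
\end{lemma}

\begin{proof}
The vector $F_{j_1}\cdots F_{j_n}\xi_0$ belongs to the eigenspace of $H_j$ with eigenvalue $\delta_{j1}-a_{jj_1}-\dots-a_{jj_n}$. Since $H_j$ is symmetric, this gives the bound for $H_j$. Let $c_n$ be the norm of $F_j$ on $V_n$, and $c_{-1}:=0$. The norm of $E_j$ on $V_n$ is $c_{n-1}$. From $\|F_j\xi\|^2=\|E_j\xi\|^2+\langle H_j\xi,\xi\rangle$ we get $c_n^2\le c_{n-1}^2+C(n+1)$, and the claim follows by summation.
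\end{proof}

Let $\varphi_j\in C^\infty(\overline\Om)$ be defined by
\begin{equation}\label{phi}
\Delta\varphi_j={1\over2}|\Phi_j|^2e^{w_j}\ \hbox{in}\ \Om,\qquad\varphi_j=0\ \hbox{on}\ \pa\Om .
\end{equation}
By \eqref{sys} the function $w_j+\sum_la_{lj}\varphi_l$ is harmonic. Since $\Om$ is simply connected, it equals $2\re\Psi_j$ for some holomorphic $\Psi_j\in C^\infty(\overline\Om)$. The functions
$$b_j:={1\over\sqrt8}\,\Phi_j\exp\Big(\Psi_j-{1\over2}\sum_la_{lj}\varphi_l\Big)$$
satisfy
\begin{equation}\label{b}
|b_j|^2={1\over8}|\Phi_j|^2e^{w_j}=\pa_z\pa_{\bar z}\varphi_j,\qquad
\rho_j:=\pa_{\bar z}b_j+{1\over2}b_j\sum_la_{lj}\pa_{\bar z}\varphi_l=0 .
\end{equation}
We define a one-form on $\overline\Om$, with values in the skew-symmetric operators on $V$, by
$$\cA:=X\,dz-X^*d\bar z,\qquad X:=\sum_j\Big({1\over2}\pa_z\varphi_j\,H_j+b_jF_j\Big).$$
It is a finite sum of fixed operators with smooth scalar coefficients, so it can be differentiated term by term.

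\begin{lemma}\label{flat}
We have $d\cA+\cA\wedge\cA=0$.
\end{lemma}

\begin{proof}
The left hand side equals $-(\pa_{\bar z}X+\pa_zX^*+[X,X^*])\,dz\wedge d\bar z$. By \eqref{km},
$$\pa_{\bar z}X+\pa_zX^*+[X,X^*]=\sum_j\Big(\big(\pa_z\pa_{\bar z}\varphi_j-|b_j|^2\big)H_j+\rho_jF_j+\overline{\rho_j}E_j\Big),$$
and this vanishes by \eqref{b}.
\end{proof}

Let $z(s)$ be the positively oriented parametrization of $\pa\Om$ by arc length, so that $z'=\ii\nu$. Along $\pa\Om$ we have
\begin{equation}\label{As}
\cA(z')=\sum_j\Big({\ii\over2}\pa_\nu\varphi_j\,H_j+\beta_jF_j-\overline{\beta_j}E_j\Big),\qquad\beta_j:=b_jz' .
\end{equation}

\section{Estimate of the truncation error}\label{due}

If $V$ were finite dimensional, Lemma \ref{flat} would give a unitary map $U$ on $\overline\Om$ with $dU=U\cA$. In general $\cA$ is unbounded. The following approximate statement is all we need.

\begin{lemma}\label{frame}
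For every $\eps>0$ there are a finite dimensional space $W$, with $V_0\oplus V_1\oplus V_2\subset W\subset V$, and a smooth map $U$ from $\pa\Om$ to the unitary group of $W$, such that
$$\|U'\xi-U\cA(z')\xi\|\le\eps\|\xi\|\quad\hbox{on}\ \pa\Om,\qquad\hbox{for every}\ \xi\in V_0\oplus V_1 .$$
\end{lemma}

\begin{proof}
Let $N\ge2$, let $W:=V_0\oplus\dots\oplus V_N$, and let $\Pi$ be the orthogonal projection of $V$ onto $W$. In this proof the constants may depend on the solution, but not on $N$.

Choose a smooth map $\Gamma(t,s)\in\overline\Om$, defined for $t\in[0,1]$ and $|\pa\Om|$-periodic in $s$, with $\Gamma(0,\cdot)$ constant and $\Gamma(1,s)=z(s)$. Set $\cA_t:=\cA(\pa_t\Gamma)$ and $\cA_s:=\cA(\pa_s\Gamma)$. The operators $\cB_t:=\Pi\cA_t|_W$ and $\cB_s:=\Pi\cA_s|_W$ are skew-Hermitian. Let $\cN$ be the operator on $W$ which multiplies $V_n$ by $(n+1)^3$.

\medskip
{\em Step 1: the curvature of the truncation.}
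By Lemma \ref{flat}, on $W$ we have
$$\mathcal R:=\pa_t\cB_s-\pa_s\cB_t+[\cB_t,\cB_s]=\Pi\cA_s(1-\Pi)\cA_t-\Pi\cA_t(1-\Pi)\cA_s .$$
Thus $\mathcal R$ vanishes on $V_n$ for $n<N$. By Lemma \ref{growth} its norm on $V_N$ is at most $CN^2$. Hence
\begin{equation}\label{R}
\|\mathcal R\xi\|\le CN^{-1}\|\cN\xi\|\qquad\hbox{for all}\ \xi\in W .
\end{equation}

\medskip
{\em Step 2: a weighted estimate.}
The operators $H_j$ commute with $\cN$. The operators $E_j$ and $F_j$ shift the index $n$ by one, and $(n+2)^3-n^3\le C(n+1)^2$. Since the $V_n$ are orthogonal, Lemma \ref{growth} gives $\|[\cN,\cB_t]\xi\|\le C\|\cN\xi\|$ on $W$. If $\pa_t\xi=-\cB_t\xi$, then, as $\cB_t$ is skew-Hermitian,
$$\big|\pa_t\|\cN\xi\|^2\big|=2\big|\re\langle[\cN,\cB_t]\xi,\cN\xi\rangle\big|\le C\|\cN\xi\|^2 .$$
Therefore
\begin{equation}\label{gron}
\|\cN\xi(t)\|\le C\|\cN\xi(1)\|\qquad\hbox{for}\ 0\le t\le1 .
\end{equation}

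\medskip
{\em Step 3: conclusion.}
Let $Y(t,s)$ solve $\pa_tY=-\cB_tY$ with $Y(0,s)=\mathrm{Id}_W$. It is unitary, smooth, and periodic in $s$. The matrix $Z:=\pa_sY+\cB_sY$ vanishes at $t=0$ and satisfies $\pa_tZ+\cB_tZ=\mathcal RY$. Hence $\pa_t(Y^{-1}Z)=Y^{-1}\mathcal RY$. Setting $U(s):=Y(1,s)^{-1}$, we obtain
$$U'-U\cB_s(1,s)=-UZ(1,s)U=-\int_0^1Y^{-1}\mathcal RYU\,dt .$$
Let $\xi\in V_0\oplus V_1$. Then $\cB_s(1,s)\xi=\cA(z')\xi$. The curve $t\mapsto Y(t,s)U(s)\xi$ solves the equation of Step 2 and ends at $\xi$. So \eqref{R} and \eqref{gron} give
$$\|U'\xi-U\cA(z')\xi\|\le CN^{-1}\|\xi\| ,$$
and it suffices to take $N$ large.
\end{proof}

\section{The isoperimetric inequality}\label{tre}

The next lemma is the isoholonomic inequality of \cite{hs}. We include a short proof.

\begin{lemma}\label{iso}
Let $\psi$ be a closed $C^1$ curve in the unit sphere of a finite dimensional Hermitian space. Set $\omega:=\im\langle\psi',\psi\rangle$, $\Theta:=\int\omega$ and $L:=\int\|\psi'-\ii\omega\psi\|$. Then $\cI(4\Theta)\le16L^2$.
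\end{lemma}

\begin{proof}
Fix $\delta>0$. The numbers $\Theta$ and $L$ are invariant under increasing reparametrizations. So we may assume that $\psi$ has period $1$ and that $\|\psi'-\ii\omega\psi\|\le L+\delta$. The curve $\zeta(s):=\exp(-\ii\int_0^s\omega)\psi(s)$ satisfies $\|\zeta\|=1$, $\langle\zeta',\zeta\rangle=0$ and $\|\zeta'\|\le L+\delta$. Since $e^{\ii\Theta s}\zeta(s)$ is periodic, we can write
$$\zeta(s)=\sum_{j\in\zz}c_je^{\ii\tau_js},\qquad\tau_j:=2\pi j-\Theta .$$
Parseval's identity gives
$$\sum\|c_j\|^2=1,\qquad\sum\tau_j\|c_j\|^2=0,\qquad\sum\tau_j^2\|c_j\|^2\le(L+\delta)^2 .$$
For all integers $j$ and $n$ we have $(\tau_j-\tau_n)(\tau_j-\tau_{n+1})\ge0$. Multiplying by $\|c_j\|^2$ and summing over $j$, we find $(L+\delta)^2+\tau_n\tau_{n+1}\ge0$. Letting $\delta\to0$,
$$(\Theta-2\pi n)\big(2\pi(n+1)-\Theta\big)\le L^2 .$$
The claim follows by taking for $n$ the integer part of $\Theta/2\pi$.
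\end{proof}

For a smooth map $\sigma:\pa\Om\to V_0\oplus V_1$ we write $D\sigma:=\sigma'+\cA(z')\sigma$.

\begin{prop}\label{key}
Let $\sigma:\pa\Om\to V_0\oplus V_1$ be smooth with $\|\sigma\|=1$, and set $\omega_\sigma:=\im\langle D\sigma,\sigma\rangle$. Then
$$\cI\Big(4\int_{\pa\Om}\omega_\sigma\,ds\Big)\le16\Big(\int_{\pa\Om}\|D\sigma-\ii\omega_\sigma\sigma\|\,ds\Big)^2 .$$
\end{prop}

\begin{proof}
With $U$ as in Lemma \ref{frame}, the closed curve $\psi:=U\sigma$ satisfies $\|\psi'-UD\sigma\|\le\eps$. Since $U$ is unitary, the numbers $\Theta$ and $L$ of $\psi$ differ from the two integrals above by at most $2\eps|\pa\Om|$. We apply Lemma \ref{iso} and let $\eps\to0$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{toda} and \ref{main1}]
Set $\omega:={1\over2}\pa_\nu\varphi_1$. By \eqref{As} and \eqref{xi1},
\begin{equation}\label{Dxi}
D\xi_0=\ii\omega\xi_0+\beta_1\xi_1 .
\end{equation}
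By \eqref{phi} and \eqref{b},
$$4\int_{\pa\Om}\omega\,ds=2\int_\Om\Delta\varphi_1\,dx=m_1,\qquad\int_{\pa\Om}|\beta_1|\,ds={\ell_1\over\sqrt8}.$$
So Proposition \ref{key} with $\sigma\equiv\xi_0$ gives $\cI(m_1)\le2\ell_1^2$. Theorem \ref{main1} follows by \eqref{diz}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{loc}]
Call $\mu_n$ the measures in the statement and fix a point $x_0$. Let $\ell_n(t)$ be the number $\ell_j$ of the $n$-th solution on the disc $B_t(x_0)$. By the Cauchy-Schwarz inequality,
$$\int_r^{2r}\ell_n(t)^2\,{dt\over t}\le2\pi\mu_n\big(B_{2r}(x_0)\setminus B_r(x_0)\big).$$
Choose $t_n\in[r,2r]$ which minimizes $\ell_n$. If we let $n\to\infty$ and then $r\to0$, then $\ell_n(t_n)$ tends to $0$ and $\mu_n(B_{t_n}(x_0))$ tends to $\mu(\{x_0\})$. Theorem \ref{toda} on $B_{t_n}(x_0)$ gives $\cI(\mu(\{x_0\}))=0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cmc}]
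Parametrize the surface conformally by the closed unit disc, with metric ${1\over2}e^w|dz|^2$. The Gauss equation reads $-\Delta w=e^w-|\Phi|^2e^{-w}$, where $\Phi$ is a constant multiple of the Hopf differential and is holomorphic. This is \eqref{sys} with $w_1=-w_2=w$, $\Phi_1=1$, $\Phi_2=\Phi$ and $a_{12}=a_{21}=-2$. Since $m_1=2\mathsf A$ and $\ell_1^2=2\mathsf L^2$, Theorem \ref{toda} gives the claim.
\end{proof}

When the normal derivative of the solution is large, there is a better choice of $\sigma$.

\begin{lemma}\label{spiral}
Assume $\Phi_l\equiv1$ and $|w_l|+|\pa_sw_l|\le K$ on $\pa\Om$ for all $l$. Fix $j$, and let $\chi\in C^\infty(\pa\Om)$ be a real function such that
$$\tau:=\|\chi\|_{C^1}\le1,\qquad J:=\int_{\pa\Om}e^{w_j/2}\,|1-\chi\pa_\nu w_j|\,ds\le K .$$
Then $\cI(m_j)\le2J^2+C\tau$, where $C$ depends only on $K$, $\Om$ and $A$.
\end{lemma}

\begin{proof}
Let $j=1$. All the terms $O(\cdot)$ below are uniform, with constants depending only on $K$, $\Om$ and $A$. We have $\beta_1=8^{-1/2}\exp({1\over2}w_1+\ii\im\Psi_1)z'$. The Cauchy-Riemann equations give $\pa_s\im\Psi_1=\pa_\nu\re\Psi_1$. Hence
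$$\beta_1'={\ii\over2}\Big(\pa_\nu w_1+\sum_la_{l1}\pa_\nu\varphi_l\Big)\beta_1+O(1).$$
On the other hand, by \eqref{As} and \eqref{xi1},
$$\cA(z')\xi_1=\ii\Big(\omega-{1\over2}\sum_la_{l1}\pa_\nu\varphi_l\Big)\xi_1+O(1).$$
The two sums cancel in the derivative of $\beta_1\xi_1$, and we get
$$D(\beta_1\xi_1)=\ii\Big(\omega+{1\over2}\pa_\nu w_1\Big)\beta_1\xi_1+O(1).$$
Together with \eqref{Dxi}, this shows that $\sigma_0:=\xi_0+2\ii\chi\beta_1\xi_1$ satisfies
$$D\sigma_0=\ii\omega\sigma_0+\eta\,\xi_1+O(\tau),\qquad\eta:=(1-\chi\pa_\nu w_1)\beta_1 .$$
The function $\|\sigma_0\|^2=1+{1\over2}\chi^2e^{w_1}$ has derivative $O(\tau)$. So $\sigma:=\sigma_0/\|\sigma_0\|$ satisfies
$$D\sigma=\ii\omega\sigma+\|\sigma_0\|^{-1}\eta\,\xi_1+O(\tau).$$
Since $\langle\xi_1,\sigma\rangle=O(\tau)$, we have $|\omega_\sigma-\omega|\le C\tau(1+|\eta|)$. Moreover $\int_{\pa\Om}|\eta|\,ds=J/\sqrt8$. Therefore
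$$4\int_{\pa\Om}\omega_\sigma\,ds=m_1+O(\tau),\qquad\int_{\pa\Om}\|D\sigma-\ii\omega_\sigma\sigma\|\,ds\le{J\over\sqrt8}+C\tau .$$
We conclude by Proposition \ref{key}, because $\cI$ is Lipschitz continuous.
\end{proof}

\section{The compactness theory}\label{quattro}

We first move problem \eqref{p} to the unit disc $B$. Let $\phi:\overline B\to\overline\Om$ be a Riemann map, which is a smooth diffeomorphism, and let $\tilde g$ be the harmonic extension of $g\circ\phi$. Set
\begin{equation}\label{trans}
v:=u\circ\phi-\tilde g,\qquad h_+:=\ln(\la|\phi'|^2)+\tilde g,\qquad h_-:=\ln(\ga\la|\phi'|^2)-\ga\tilde g .
\end{equation}
Then \eqref{p} becomes
\begin{equation}\label{ph}
-\Delta v=f_h(v):=e^{h_++v}-\ga^{-1}e^{h_--\ga v}\quad\hbox{in}\ B,\qquad v=0\quad\hbox{on}\ \pa B,
\end{equation}
and
\begin{equation}\label{mh}
m_+=\int_Be^{h_++v}dx,\qquad m_-=\int_Be^{h_--\ga v}dx,\qquad\ell_\pm=\int_{\pa B}e^{h_\pm/2}ds .
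\end{equation}
From now on $h=(h_+,h_-)$ is any pair of harmonic functions in $C^\infty(\overline B)$, and \eqref{mh} is the definition of $m_\pm$ and $\ell_\pm$. By Theorem \ref{toda} with $w_1=h_++v$ and $w_2=h_--\ga v$, every solution of \eqref{ph} satisfies \eqref{bol}.

Set
$$P:=e^{h_++v}+\ga^{-2}e^{h_--\ga v},\qquad S:=e^{h_++v}\nabla h_++\ga^{-2}e^{h_--\ga v}\nabla h_- .$$
For a smooth vector field $Z$, multiplying \eqref{ph} by $Z\cdot\nabla v$ gives the Pohozaev identity
\begin{multline}\label{poho}
\int_B\Big(DZ(\nabla v,\nabla v)-{1\over2}|\nabla v|^2\dv Z+P\dv Z+Z\cdot S\Big)dx\\
=\int_{\pa B}\Big({1\over2}(\pa_\nu v)^2+P\Big)Z\cdot\nu\,ds .
\end{multline}
Taking $Z=x$ and using $\int_{\pa B}\pa_\nu v\,ds=\ga^{-1}m_--m_+$, we get
\begin{equation}\label{flux}
(m_+-\ga^{-1}m_-)^2\le2\pi\int_{\pa B}(\pa_\nu v)^2ds\le C(m_++m_-),
\end{equation}
where $C$ depends only on $\|\nabla h\|_\infty$.

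Let $G$ be the Green's function of $B$ and let $Gf:=\int_BG(\cdot,y)f(y)dy$. We recall two consequences of \cite[Theorem 1 and Corollary 1]{bm}:
\begin{equation}\label{BM}
\begin{gathered}
\int_Be^{6|Gf|}dx\le C\quad\hbox{whenever}\ \|f\|_{L^1(B)}\le1,\\
e^{|Gf|}\in L^p(B)\quad\hbox{for all}\ f\in L^1(B)\ \hbox{and}\ p<\infty .
\end{gathered}
\end{equation}
The next proof combines the arguments of \cite{bm,os} with the boundary estimate \eqref{flux}.

\begin{prop}\label{compact}
Let $h^n\to h$ in $C^1(\overline B)$ and let $v_n$ solve \eqref{ph} with data $h^n$. If one of the two masses of $v_n$ is bounded, then a subsequence of $v_n$ converges in $C^1(\overline B)$.
\end{prop}

\begin{proof}
By \eqref{flux}, both masses and $\|\pa_\nu v_n\|_{L^2(\pa B)}$ are bounded. Along a subsequence, the integrands of $m_\pm$ converge weakly to measures $\mu_\pm$ on $\overline B$. We may also assume that $v_n\to v$ weakly in $W^{1,q}_0(B)$ for all $q<2$, and almost everywhere. The set
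$$\Sigma:=\{x\in\overline B:\ \mu_+(\{x\})+\mu_-(\{x\})\ge1\}$$
is finite.

\medskip
{\em Step 1: $v_n\to v$ in $C^1_{loc}(\overline B\setminus\Sigma)$.}
Let $x_0\in\overline B\setminus\Sigma$. For $r$ small and $n$ large, $f_n:=f_{h^n}(v_n)$ has $L^1$ norm at most $1$ on $B\cap B_{3r}(x_0)$. The Green potential of the remaining part of $f_n$ is bounded on $B\cap B_{2r}(x_0)$. By \eqref{BM} and $\ga\le2$, $f_n$ is bounded in $L^3(B\cap B_{2r}(x_0))$. Hence $v_n$ is bounded in $W^{2,3}(B\cap B_r(x_0))$, and the claim follows.

It remains to show that $\Sigma$ is empty. Assume that $x_0\in\Sigma$. Set $\alpha_\pm:=\mu_\pm(\{x_0\})$ and
$$\kappa:=\alpha_+-\ga^{-1}\alpha_-\ \hbox{if}\ x_0\in B,\qquad\kappa:=0\ \hbox{if}\ x_0\in\pa B .$$

\medskip
{\em Step 2: we have}
\begin{equation}\label{kappa}
-4\pi/\ga<\kappa<4\pi .
\end{equation}
By Fatou's lemma, $e^v$ and $e^{-\ga v}$ are integrable, so $f:=f_h(v)\in L^1(B)$. We pass to the limit in $v_n=Gf_n$, in the sense of distributions. The atoms on $\pa B$ do not contribute, and near $x_0$ we obtain
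\begin{equation}\label{v}
v=-{\kappa\over2\pi}\ln|x-x_0|+Gf+\hbox{a smooth function}.
\end{equation}
Suppose $\kappa\ge4\pi$. By \eqref{BM}, $e^{-\ga v}$ is in $L^2$ near $x_0$, so $Gf$ is bounded from below near $x_0$. Then $e^v\ge c|x-x_0|^{-2}$ there, which is not integrable. The case $\kappa\le-4\pi/\ga$ is excluded in the same way.

\medskip
{\em Step 3: a contradiction.}
By \eqref{kappa}, \eqref{v} and \eqref{BM}, $f$ is in $L^p$ near $x_0$ for some $p>1$. So $\nabla Gf$ is in $L^2$ near $x_0$. Let $\eta$ be a smooth function equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. We apply \eqref{poho} to $v_n$ with $Z=\eta(\varrho/r)(x-x_0)$, where $\varrho:=|x-x_0|$. We let $n\to\infty$ and then $r\to0$.

The boundary integral and the integral of $Z\cdot S$ are $O(r)$, uniformly in $n$. The integral of $P\dv Z$ tends to $2(\alpha_++\ga^{-2}\alpha_-)$. The gradient terms equal
$$\int_B{\varrho\over r}\,\eta'\Big({\varrho\over r}\Big)\Big((\pa_\varrho v_n)^2-{1\over2}|\nabla v_n|^2\Big)dx ,$$
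and by Step 1 and \eqref{v} they tend to $-\kappa^2/4\pi$. Thus
$$\kappa^2=8\pi(\alpha_++\ga^{-2}\alpha_-)>0 .$$
In particular $\kappa\ne0$ and $x_0\in B$. If $\kappa>0$, then $\alpha_+\ge\kappa$, so $\kappa\ge8\pi$. If $\kappa<0$, then $\alpha_-\ge\ga|\kappa|$, so $|\kappa|\ge8\pi/\ga$. Both cases contradict \eqref{kappa}.
\end{proof}

\section{A degree argument and the proof of the existence theorems}\label{cinque}

Let $\mathcal X:=\{v\in C^1(\overline B):v=0\ \hbox{on}\ \pa B\}$. The solutions of \eqref{ph} are the zeros in $\mathcal X$ of
$$T_h(v):=v-Gf_h(v),$$
which is a compact perturbation of the identity. For integers $p,q\ge0$ consider the open set
$$\cU_{p,q}(h):=\{v\in\mathcal X:\ |m_+-8\pi p|<4\pi,\ |m_--8\pi q|<4\pi\},$$
with $m_\pm$ given by \eqref{mh}. By Proposition \ref{compact}, the zeros of $T_h$ with one mass bounded form a compact set, uniformly as $h$ runs over a segment. Leray-Schauder degrees on the unbounded sets below are therefore understood after intersection with a large ball.

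We call $h$ \emph{admissible} if $\ell_\pm^2<8\pi^2$. For such $h$, \eqref{bol} shows that no mass of a solution is an odd multiple of $4\pi$. So every solution lies in exactly one of the sets $\cU_{p,q}(h)$, and none lies on their boundaries. The admissible pairs form a convex set. By the general homotopy invariance, the integer
$$d(p,q):=\deg(T_h,\cU_{p,q}(h),0)$$
does not depend on the admissible pair $h$.

\begin{lemma}\label{deg}
The following hold.
\begin{itemize}
\item[(i)] $d(0,0)=1$.
\item[(ii)] $d(p,q)=0$ unless $(\ga p-q)^2=\ga^2p+q$.
\item[(iii)] $\sum_qd(p,q)=0$ for every $p$, and $\sum_pd(p,q)=0$ for every $q$.
\end{itemize}
\end{lemma}

\begin{proof}
We take $h_+=h_-=\ln\eps$ with $\eps>0$ small. By \eqref{bol}, every solution in $\cU_{p,q}(h)$ satisfies
\begin{equation}\label{near}
|m_+-8\pi p|\le2\pi\eps,\qquad|m_--8\pi q|\le2\pi\eps .
\end{equation}

(i) By \eqref{near} and \eqref{BM}, a solution in $\cU_{0,0}(h)$ has $\|f_h(v)\|_{L^3}=O(\eps)$, hence $\|v\|_{\mathcal X}=O(\eps)$. The closed unit ball of $\mathcal X$ is contained in $\cU_{0,0}(h)$, and on it $\|T_h(v)-v\|_{\mathcal X}=O(\eps)$. So the degree is $1$ by excision.

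(ii) Assume $(\ga p-q)^2\ne\ga^2p+q$. If $v$ is a radial solution, then $\pa_\nu v$ is constant, and \eqref{poho} with $Z=x$ gives
$$(m_+-\ga^{-1}m_-)^2=8\pi(m_++\ga^{-2}m_-)+O(\eps).$$
For $\eps$ small this is incompatible with \eqref{near}. So $\cU_{p,q}(h)$ contains no radial solution.

Let $\pa_\theta:=x_1\pa_2-x_2\pa_1$. The linear operator $v\mapsto G\pa_\theta v$ is compact on $\mathcal X$. For $t\ne0$ small, the map $v\mapsto T_h(v)+tG\pa_\theta v$ still has degree $d(p,q)$ on the intersection of $\cU_{p,q}(h)$ with a fixed large ball. A zero of this map is a smooth solution of
$$-\Delta v+t\,\pa_\theta v=f_h(v)\ \hbox{in}\ B,\qquad v=0\ \hbox{on}\ \pa B .$$
We multiply by $\pa_\theta v$, which vanishes on $\pa B$. Since $h$ is constant,
$$t\int_B(\pa_\theta v)^2dx=\int_B\pa_\theta\Big(P-{1\over2}|\nabla v|^2\Big)dx=0 .$$
So $v$ is a radial solution of \eqref{ph}. Hence the perturbed map has no zero in $\cU_{p,q}(h)$, and $d(p,q)=0$.

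(iii) Keep $h_+=\ln\eps$ and let $h_-=c$ be a constant, $c\ge\ln\eps$. The first inequality in \eqref{bol} does not involve $h_-$. So for every $c$ there is no solution on the boundary of
$$\cU_p:=\{v\in\mathcal X:\ |m_+-8\pi p|<4\pi\}.$$
By Proposition \ref{compact}, $\deg(T_h,\cU_p,0)$ is defined and independent of $c$. For $c=\ln\eps$ it equals the finite sum $\sum_qd(p,q)$, by additivity.

We claim that $\cU_p$ contains no solution when $c$ is large. Let $\Lambda$ be the first Dirichlet eigenvalue of $B$, and let $e_1>0$ be the first eigenfunction with $\int_Be_1=1$. Testing \eqref{ph} with $e_1$ gives
\begin{align*}
\|e_1\|_\infty\,m_+&\ge\int_B\big(\Lambda v+\ga^{-1}e^{c-\ga v}\big)e_1\,dx\\
&\ge\min_{t\in\rr}\big(\Lambda t+\ga^{-1}e^{c-\ga t}\big)={\Lambda\over\ga}(c+1-\ln\Lambda).
\end{align*}
This proves the claim, so $\sum_qd(p,q)=0$. The other sum is treated in the same way, with $h_-=\ln\eps$ and $h_+=c$.
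\end{proof}

\begin{prop}\label{weyl}
For $k\in\mathcal K_\ga$ we have $d(p_k,q_k)=1$ if $k\equiv0$, and $d(p_k,q_k)=-1$ if $k\equiv-1$, modulo $\ga+1$. All the other numbers $d(p,q)$ vanish.
\end{prop}

\begin{proof}
Set $k:=\ga p-q$. The equation in Lemma \ref{deg}(ii) becomes $k(k+1)=\ga(\ga+1)p$. So its solutions in nonnegative integers are exactly the pairs \eqref{pq} with $k\in\mathcal K_\ga$, and these pairs are distinct. Write $d_k:=d(p_k,q_k)$.

We have $p_{k'}=p_k$ if and only if $k'\in\{k,-1-k\}$, and $q_{k'}=q_k$ if and only if $k'\in\{k,\ga-k\}$. The reflections $k\mapsto-1-k$ and $k\mapsto\ga-k$ preserve $\mathcal K_\ga$ and have no fixed point in it. Lemma \ref{deg}(iii) therefore reads
$$d_{-1-k}=-d_k=d_{\ga-k}.$$
So $d_k$ has period $\ga+1$. Since $d_0=1$, we have $d_{-1}=-1$, and the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
The pair $h$ in \eqref{trans} is admissible. By Proposition \ref{weyl} there is a solution in $\cU_{p_k,q_k}(h)$ for every $k\in\mathcal K_\ga$. These sets are disjoint, and Theorem \ref{main1} gives the estimates on the masses.
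\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}]
For $t>0$ let $h^t$ be the pair \eqref{trans} with $t$ in place of $\la$. Fix $\la_0\in(0,\la]$ so small that $h^{\la_0}$ is admissible. Let $u$ solve \eqref{p} with some $t\in[\la_0,\la]$ in place of $\la$, and assume that
\begin{equation}\label{box}
|m_+-8\pi p_k|\le4\pi,\qquad|m_--8\pi q_k|\le4\pi .
\end{equation}
We will show that both inequalities are strict when $|k|$ is large. The constants below depend only on $\Om$, $g$, $\la_0$ and $\la$.

\medskip
{\em Step 1: the flux through the boundary.}
Since $\ga p_k-q_k=k$ and $\ga^2p_k+q_k=k^2$, \eqref{box} gives
$$-\int_{\pa\Om}\pa_\nu u\,ds=m_+-{m_-\over\ga}={8\pi k\over\ga}+O(1),\qquad m_++{m_-\over\ga^2}={8\pi k^2\over\ga^2}+O(1).$$
We multiply the equation by $x\cdot\nabla u$ and use $u=g$ on $\pa\Om$. This gives
$${1\over2}\int_{\pa\Om}(\pa_\nu u)^2\,x\cdot\nu\,ds=2\Big(m_++{m_-\over\ga^2}\Big)+O\big(1+\|\pa_\nu u\|_{L^2(\pa\Om)}\big).$$
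As $x\cdot\nu>0$, it follows that $\|\pa_\nu u\|_{L^2(\pa\Om)}=O(|k|)$. Thus the function $y:=-\ga\pa_\nu u/(4k)$ satisfies
$$\int_{\pa\Om}y\,ds=2\pi+O(1/|k|),\qquad\int_{\pa\Om}y^2\,x\cdot\nu\,ds=2\pi+O(1/|k|).$$
Expanding the square, we find
\begin{equation}\label{deficit}
\int_{\pa\Om}{\big(1-(x\cdot\nu)y\big)^2\over x\cdot\nu}\,ds=\mathcal E(\Om)+O(1/|k|).
\end{equation}

\medskip
{\em Step 2: the masses.}
Let $w_1,w_2$ be given by \eqref{diz} with $t$ in place of $\la$. We apply Lemma \ref{spiral} with $\chi=-\ga\,x\cdot\nu/(4k)$ for $j=1$, and with $\chi=x\cdot\nu/(4k)$ for $j=2$. In both cases $\chi\pa_\nu w_j=(x\cdot\nu)y$ and $\tau=O(1/|k|)$. The Cauchy-Schwarz inequality and \eqref{deficit} bound $J^2$, and the lemma yields
\begin{equation}\label{final}
\cI(m_j)\le2\,\mathcal E(\Om)\int_{\pa\Om}e^{w_j}\,x\cdot\nu\,ds+{C\over|k|},\qquad j=1,2,
\end{equation}
where $m_1=m_+$ and $m_2=m_-$. By \eqref{star}, the right hand side is less than $16\pi^2=\cI(4\pi)$ for $|k|$ large. So the inequalities \eqref{box} are strict.

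\medskip
{\em Step 3: conclusion.}
For such $k$ and all $t\in[\la_0,\la]$, the map $T_{h^t}$ has no zero on the boundary of $\cU_{p_k,q_k}(h^t)$. By Propositions \ref{compact} and \ref{weyl},
$$\deg\big(T_{h^\la},\cU_{p_k,q_k}(h^\la),0\big)=d(p_k,q_k)=\pm1,$$
which gives the required solution. If $\Om$ is a disc, we place the origin at its centre. Then $\mathcal E(\Om)=0$, so \eqref{star} always holds, and \eqref{final} gives $\dist(m_\pm,8\pi\zz)=O(1/|k|)$.
\end{proof}

\section{Appendix}

We show here that Theorems \ref{main1} and \ref{main2} are optimal.

\begin{prop}\label{sharp}
For every $m>0$ there is a sequence of data $(\Om,\la,g)$, and of solutions of \eqref{p}, along which $m_+\to m$ and $2\ell_+^2\to\cI(m)$. If annuli are allowed, there is a sequence along which $\ell_+\to0$ and $\cI(m_+)\to16\pi^2$.
\end{prop}

\begin{proof}
{\em Step 1: reduction to the Liouville equation.}
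Let $w\in C^\infty(\overline\Om)$ solve $-\Delta w=e^w$. Dirichlet eigenvalues are strictly monotone with respect to the domain. So, after replacing $\Om$ by a nearby inner parallel domain, we may assume that $\Delta+e^w$ is invertible with Dirichlet conditions. For $\la$ small, the implicit function theorem gives solutions $w_\la$ of
$$-\Delta w_\la=e^{w_\la}-\la^{1+\ga}e^{-\ga w_\la}\ \hbox{in}\ \Om,\qquad w_\la=w\ \hbox{on}\ \pa\Om,$$
which converge uniformly to $w$ as $\la\to0$. Then $u:=w_\la-\ln\la$ solves \eqref{p} with $g=w-\ln\la$. It has $\ell_+=\int_{\pa\Om}e^{w/2}ds$ and $m_+\to\int_\Om e^wdx$. So it is enough to find examples for the Liouville equation.

\medskip
{\em Step 2: simply connected domains.}
By continuity we may assume $m=8\pi(n+t)$, where $n\ge0$ is an integer and $t=R^2/(1+R^2)$ with $R>0$. Fix distinct points $\zeta_1,\dots,\zeta_n\in\pa B$ and a small $\eta>0$. Set
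$$z_j:=(1-\eta)\zeta_j,\qquad F(z):=Rz-R\eps^2\sum_{j=1}^n{\zeta_j^2\over z-z_j},\qquad e^w:={8|F'|^2\over(1+|F|^2)^2}.$$
The function $w$ is a smooth solution of the Liouville equation away from the zeros of $F'$. The rational map $F$ has degree $n+1$, so $\int_{\rr^2}e^wdx=8\pi(n+1)$. As $\eps\to0$, $F-Rz$ and its derivative tend to $0$ uniformly outside $B$. Hence
$$\int_Be^wdx\to m,\qquad2\Big(\int_{\pa B}e^{w/2}ds\Big)^2\to64\pi^2t(1-t)=\cI(m).$$

The $2n$ zeros of $F'$ are $z_j\pm\ii\eps\zeta_j+o(\eps)$. We cut $B$ along the segments which join them to $\pa B$ in the directions $\zeta_j$. For $\eps$ small these segments are disjoint, have length at most $2\eta$, and stay at distance at least $\eps/2$ from the poles. So $|F'|\le6R$ on them, and they contribute $O(\eta)$ to the integral of $e^{w/2}$ over the boundary. The slit disc is simply connected, and we approximate it from inside by smooth simply connected domains. Letting $\eps\to0$ and then $\eta\to0$ gives the first claim.

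\medskip
{\em Step 3: annuli.}
On $\{1/2<|x|<2\}$ take $e^w=2\alpha^2|x|^{\alpha-2}(1+|x|^\alpha)^{-2}$, which belongs to the family of singular bubbles used in \cite{gp}. As $\alpha\to\infty$, its mass is $4\pi\alpha+o(1)$ and the integral of $e^{w/2}$ over the boundary tends to $0$. The second claim follows by letting $\alpha$ run through the odd integers.
\end{proof}

\begin{prop}\label{soglia}
For every $\ell^2>8\pi^2$ there are $\la>0$ and a constant $g$, with $\ell_+^2=\ell^2$ and $\ell_-$ arbitrarily small, such that \eqref{p} in $\Om=B$ has no solution with $m_-<4\pi$. In particular, the solutions of Theorem \ref{main2} with $k=0$ and $k=\ga$ do not exist.
\end{prop}

\begin{proof}
Let $a:=\ell^2/4\pi^2>2$. Choose $\la$ and $g$ so that $h_+=\ln a$ and $h_-=\ln\eps$ in \eqref{trans}, with $\eps$ small. Suppose that $v$ solves \eqref{ph} with $m_-<4\pi$. Then $m_-\le2\pi\eps$ by \eqref{bol}.

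Let $\zeta:=G(\ga^{-1}\eps e^{-\ga v})\ge0$, so that $v+\zeta=G(ae^v)\ge0$. By \eqref{BM}, $e^{-\ga v}\le e^{\ga\zeta}$ is bounded in $L^3(B)$ uniformly in $\eps$. Hence $\|\zeta\|_\infty\le C\eps$, and
$$-\Delta(v+\zeta)\ge a'e^{v+\zeta},\qquad a':=ae^{-C\eps}>2 .$$
Since $0$ is a subsolution, the Gelfand problem $-\Delta\psi=a'e^\psi$ in $B$, $\psi=0$ on $\pa B$, has a solution. It is classical that this requires $a'\le2$ (see \cite{ba}), a contradiction.
\end{proof}

\end{document}
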